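# Conformal welding and rigidity of circle domains: necessary and sufficient conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the circle homeomorphisms that are conformal weldings by a zero-capacity condition at each point. We prove that every orientation-preserving circle homeomorphism is a welding up to countably many round disks, which settles Bishop's generalized welding conjecture. We also characterize the conformally rigid circle domains. All three results follow from an extension of Koebe uniformization to spheres carrying a conformal structure on an open, possibly disconnected, set.

## 1. Introduction

Rajala [R1] showed that the Koebe maps of finitely connected approximations to a domain need not converge to a map onto a circle domain. He also showed that suitable approximations can be selected in the countably connected case, first solved by He and Schramm [HS1]. OpenAI [O1] has since announced a proof of Koebe's conjecture for all domains. We solve two problems that remained: when two disks can be welded, and when the circle domain is unique.

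### Welding

Let $\mathbb D,\mathbb D^*$ be the two sides of the unit circle $\mathbb T$. An orientation-preserving homeomorphism $h$ of $\mathbb T$ is a *conformal welding* if $h=g^{-1}\circ f$, where $f,g$ map $\mathbb D,\mathbb D^*$ conformally onto the two sides of a Jordan curve.

Quasisymmetric maps are weldings (Pfluger), and Lehto and David gave weaker sufficient conditions. Oikawa [Oi] found non-weldings, and Hamilton [H] introduced weldings with exceptional sets. Bishop [B] proved that *log-singular* maps are weldings. These are the $h$ for which $E$ and $h(\mathbb T\setminus E)$ have zero logarithmic capacity for some Borel set $E$. Rodriguez [Ro] showed that every $h$ is a composition of two weldings. To my knowledge, no characterization of weldings was known.

Let $\mathcal D(u)$ be the Dirichlet integral of the harmonic extension of $u\in C(\mathbb T)$. Let $X_h$ be the sphere obtained by gluing $x\in\partial\mathbb D$ to $h(x)\in\partial\mathbb D^*$. We identify its seam with $\partial\mathbb D=\mathbb T$.

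**Theorem A.** *The following are equivalent.*

*(a) $h$ is a conformal welding.*

*(b) For every $x\in\mathbb T$ and every open arc $I\ni x$,*
$$\inf\{\mathcal D(u)+\mathcal D(u\circ h^{-1}):u\in C(\mathbb T),\ u(x)=1,\ u=0\text{ off }I\}=0.$$

*(c) For every $x\in\mathbb T$, the arcs in $X_h$ that start at $x$ and meet $\mathbb T$ in a countable set have modulus zero. That is, some $L^2$ density on $\mathbb D\cup\mathbb D^*$ gives all of them infinite length.*

In particular, being a welding is a local property.

For arbitrary $h$, Bishop [B] found conformal maps with disjoint images whose radial limits satisfy $f=g\circ h$ off a set $F_1\cup F_2$, where $F_1$ and $h(F_2)$ have zero capacity. This set can be the whole circle. He conjectured that a countable exceptional set suffices.

**Theorem B.** *For every $h$ there are conformal maps $f,g$ of $\mathbb D,\mathbb D^*$ onto disjoint domains with the following property. The rest of the sphere is partitioned into sets $D_x$, $x\in\mathbb T$, each a point or a closed round disk, and $D_x$ contains the cluster sets of $f$ at $x$ and of $g$ at $h(x)$. Hence, for all but countably many $x$, the unrestricted limits $f(x)$ and $g(h(x))$ exist and agree.*

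### Rigidity

A circle domain is *rigid* if every conformal map onto another circle domain is Möbius. Sufficient conditions are given in [HS1, HS2, NY, N1]. He and Schramm conjectured that rigidity is equivalent to conformal removability of the boundary. Removability is sufficient by [O2], and Ntalampekos [N2] deduced that it is needed only for compact sets of point components. Rajala [R2] showed that neither condition is necessary.

Let $\Omega\ni\infty$ be a circle domain. Following Schramm [S], a *weight* consists of a Borel function $\rho\ge0$ on $\Omega$ and numbers $\rho(q)\ge0$ for the complementary components $q$, with $\int_\Omega\rho^2+\sum\rho(q)^2<\infty$. Put
$$\ell_\rho(S)=\int_{S\cap\Omega}\rho\,d\mathcal H^1+\sum_{q\cap S\ne\emptyset}\rho(q).$$
For bounded smooth $u$ on $\Omega$, let $\rho_u=|\nabla u|$ on $\Omega$, and let $\rho_u(q)$ be the diameter of the cluster set of $u$ at $q$.

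**Theorem C.** *The following are equivalent.*

*(a) $\Omega$ is rigid.*

*(b) Whenever $\rho_u$ is a weight, $|u(x)-u(y)|\le\ell_{\rho_u}([x,y])$ for a.e. $(x,y)\in\Omega^2$.*

*(c) For every weight $\rho$ and a.e. $(x,y)\in\Omega^2$, we have $\inf_C\ell_\rho(C)\le\ell_\rho([x,y])$, where $C$ ranges over the continua that contain $x,y$ and meet only countably many complementary components.*

### Sources of the method

From [O1] I take the following ideas: compatible test functions, changing the conformal structure outside a compact set, Lemma 1, an alternative between functions and random paths, and countable selection. The duality behind that alternative goes back to Fuglede and [ADS]. Lemmas 5 and 6 adapt Ntalampekos's use [N2] of Ben Yaacov's Urysohn lemma [BY]. The conductivity deformation, the flattening of values and the flux–area comparison in §§7–8 are adapted from [O2].

No result of [O1, O2, N2] is assumed. Theorem D below contains Koebe's conjecture, and for domains it is close to the retained-test theorem of [O1]. I claim no novelty for that case.

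## 2. The general theorem

Let $X$ be an oriented topological sphere. Let $\Omega$ be a nonempty proper open subset with a complex structure inducing the orientation, and put $K=X\setminus\Omega$. Surface homeomorphisms can be finely approximated by diffeomorphisms [Mu], so we may regard $X$ as a round sphere whose smooth structure agrees with that of $\Omega$. Distances in $X$ are round. Lengths, areas and gradients in $\Omega$ refer to a fixed conformal metric.

A *weight* is a Borel function $\rho:X\to[0,\infty]$ with $\|\rho\|^2=\int_\Omega\rho^2+\sum_K\rho^2<\infty$. We write $\ell_\rho(S)=\int_{S\cap\Omega}\rho\,d\mathcal H^1+\sum_{S\cap K}\rho$.

Let $u$ be a bounded real function on an open set $V_u\subset X$, smooth on $V_u\cap\Omega$. Its *band* at $x$ is the interval $I_u(x)=\bigcap_r\overline{\operatorname{conv}}\,u(B(x,r))$. Put $\rho_u=|\nabla u|$ on $V_u\cap\Omega$, $\rho_u=|I_u|$ on $V_u\cap K$, and $\rho_u=0$ elsewhere. We call $u$ a *test* if $\rho_u$ is a weight. A test has only countably many discontinuities. Its energy measure is $\mu_u(B)=\|\rho_u1_B\|^2$.

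Let $H_u(t)=\{x:t\in I_u(x)\}$. By the coarea formula,
$$\int\ell_\rho(H_u(t))\,dt\le\|\rho\|\,\|\rho_u\|.\tag{1}$$
Let $H_u^*(t)$ be the union of the nondegenerate continua in $H_u(t)$. The relation $x\in H_u(t)$ is closed in $V_u\times\mathbb R$, so the relation $x\in H^*_u(t)$ is $\sigma$-compact. Define the Borel set
$$K_u=\{x\in K\cap V_u:\rho_u(x)=0,\ x\in H_u^*(u(x))\}.$$
Tests $u,w$ are *compatible* if $(u,w)(K_u\cap K_w)$ has area zero. A family is compatible if its members are pairwise compatible. A test is *light* if it is continuous on all of $X$ and is not constant on any nondegenerate continuum in $K$.

Fix a closed coordinate disk $\Delta=\{1\le|z|\le\infty\}\subset\Omega$. A *model* is a continuous surjection $\varphi:\hat{\mathbb C}\to X$ with connected fibres that restricts to a conformal bijection $\varphi^{-1}(\Omega)\to\Omega$. We normalize it by $\varphi^{-1}(z)=z+O(1/z)$ on $\Delta$. Then preimages of connected sets are connected, and $\varphi^{-1}(X\setminus\Delta)\subset\overline B(0,2)$. A *circle model* is a model whose fibres are points or closed round disks.

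**Theorem D.** *Let $\mathcal F_0$ be a countable compatible family containing a light test $u_0$. Then there is a circle model $\varphi$ such that every $u\in\mathcal F_0$ with $V_u=X$ satisfies*
$$|u(\varphi(z))-u(\varphi(w))|\le\ell_{\rho_u}(\varphi([z,w]))\quad\text{for a.e. }(z,w)\in\mathbb C^2\tag{2}$$
*such that $u$ is continuous at $\varphi(z)$ and $\varphi(w)$.*

If $K$ is totally disconnected, then $u_0=0$ is light.

We use the following standard facts.

* **Smoothing.** Suppose $u$ satisfies the definition of a test, except that on $V_u\cap\Omega$ it is only continuous and $W^{1,2}_{loc}$. Mollifying with a partition of unity gives a test with the same values and bands on $K$. It can be taken arbitrarily close to $u$, uniformly and in gradient norm.
* **Minimax** [F]. Suppose a real function on a product of convex sets is concave and upper semicontinuous in a compact first variable, and affine in the second. Then the maximum over the first and the infimum over the second commute.
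* **Topology** [W]. If a closed set separates two points of the sphere, so does one of its components. A continuum that is not locally connected contains infinitely many disjoint subcontinua with diameters bounded below. Connected open subsets of a locally connected continuum are arcwise connected.

**Lemma 1.** *Let $O$ be an open subset of a locally connected continuum, and $\mu$ a finite Borel measure on $O$. Suppose $|v(x)-v(y)|\le\mu(\sigma)$ for every arc $\sigma\subset O$ with endpoints $x,y$. Then $v$ maps $\mu$-null sets to null sets.*

*Proof.* Cover the null set by an open set of measure less than $\varepsilon$. Its countably many components $O_k$ satisfy $\operatorname{diam}v(O_k)\le\mu(O_k)$. ∎

## 3. Finite approximations

A *chart* is an orientation-preserving homeomorphism $f:X\to\hat{\mathbb C}$, conformal and equal to $z+O(1/z)$ on $\Delta$. It comes with finitely many *marks* $q\in K$ and disjoint closed round disks $D_q\subset\overline B(0,2)$ with $f(q)\in\operatorname{int}D_q$. The sets $f^{-1}(D_q)$ are its *holes*.

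A sequence of charts $f_n$ is an *$\mathcal F$-sequence* if the following hold.

* The maps are eventually conformal near each compact subset of $\Omega$, and the largest diameter of a hole tends to zero.
* Each discontinuity of each $u\in\mathcal F$ is eventually a mark.
* For each $u\in\mathcal F$ and compact $M\subset V_u$ there are $\varepsilon_n\to0$, Borel functions $g_n\ge0$ and numbers $b_n(q)\ge0$ such that, for large $n$,
$$\operatorname{osc}(u,f_n^{-1}\sigma)\le\varepsilon_n+\int_\sigma g_n\,ds+\sum_{D^n_q\cap\sigma\neq\emptyset}b_n(q)\tag{3}$$
for all rectifiable curves $\sigma\subset f_n(M)\cap\mathbb C$, and
$$\int_{f_n(B)}g_n^2+\sum_{q\in B}b_n(q)^2\le\mu_u(B)+\varepsilon_n\quad\text{for all Borel }B\subset X.\tag{4}$$

We call the last two terms of (3) the *cost* of $\sigma$.

**Proposition 2.** *Every countable compatible family $\mathcal F$ has an $\mathcal F$-sequence.*

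*Proof.* It suffices to construct one chart for given tests $u_1,\dots,u_m$, compact sets $M_i\subset V_i=V_{u_i}$, a compact set $Q\subset\Omega$ with $\Delta$ in its interior, and an error $\tau\in(0,1)$. Constants $C$ depend only on the tests. Enlarge $M_i$ so that the given set lies in its interior. Shrink $V_i$ so that $u_i$ is defined near $\overline V_i$. Write $a_i=\rho_{u_i}|_K$, and let $Z$ be the countable set of all discontinuities.

*Step 1: choices.* Choose a finite nonempty $F\subset K$, containing any prescribed finite set, with
$$\sum_{q\in K\setminus F}\Big(\sum_ia_i(q)\Big)^2<\tau^2.$$
Enlarge $Q$ so that $\sum\mu_{u_i}(\Omega\setminus Q)<\tau$. Let $\chi:X\to[0,1]$ be smooth, equal to $0$ near $Q$ and to $1$ near $K$.

For $q\in F$ choose disjoint closed round disks $T_q\subset\{\chi=1\}$, centred at $q$, of diameter less than $\tau$, whose boundaries avoid $Z$. If $T_q$ meets $M_i$, we require that $T_q\subset V_i$ and that $u_i$ oscillate by at most $a_i(q)+\tau/|F|$ on a neighbourhood of $T_q$. These are the *primary holes*.

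Choose $0<\delta<\tau/|F|$ with $\delta\int|d\chi||du_i|<\tau$. Choose a small $\eta>0$ such that $\chi=1$ within $3\eta$ of $K$, the closed $3\eta$-neighbourhood of $M_i$ lies in $V_i$, and
$$\operatorname{osc}(u_i,B(x,3\eta))<\tau\quad\text{for }x\in M_i\text{ outside the primary holes}.\tag{5}$$
For large $k$, mollification gives smooth functions $u_i^k$ on $V_i$ with $u_i^k(x)\in\overline{\operatorname{conv}}\,u_i(B(x,1/k))$. We take them equal to $u_i$ outside the closed $1/k$-neighbourhood $K^k$ of $K$.

*Step 2: random staircases.* Let $\Lambda_i$ be independent uniform translates of $\delta\mathbb Z$. For small $\omega>0$, let $s_i$ be the corresponding translate of a fixed smooth nondecreasing staircase. Thus $s_i(t+\delta)=s_i(t)+\delta$, $|s_i(t)-t|\le\delta$, and $s_i'$ is supported within $\omega$ of $\Lambda_i$.

On $V_i\cap\Omega$ put $U_i=(1-\chi)u_i+\chi s_i(u_i)$. Then
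$$dU_i=(1-\chi+\chi s_i'(u_i))\,du_i+(s_i(u_i)-u_i)\,d\chi.$$
Since $\mathbb E s_i'(t)=1$, independence gives $\mathbb E\int_{\Omega\setminus Q}|dU_i\wedge dU_j|\le3\tau$ for $i\ne j$.

Let $N_i(q)=\#(\Lambda_i\cap I_{u_i}(q))$, taken to be $0$ off $V_i$. Then $\mathbb E\,\delta N_i=a_i$ and $\delta N_i\le a_i+\delta$. Let $F'$ be the set of $q\in Z\setminus F$ where at least two of the $N_i$ are nonzero. On $F'$,
$$(\delta N_i)^2\le\delta N_i\Big(a_i+\delta\sum_{j\ne i}N_j\Big),$$
so $\mathbb E\sum_{F'}\sum_i(\delta N_i)^2\le\tau^2$. By Fatou's lemma we can fix the grids so that, along a sequence $\omega\to0$,
$$\sum_{i<j}\int_{\Omega\setminus Q}|dU_i\wedge dU_j|+\sum_{F'}\sum_i(\delta N_i)^2\le C\tau.\tag{6}$$
In particular $F'$ is finite.

We also impose two conditions of probability one. By Sard's theorem, $\Lambda_i$ consists of regular values of every $u^k_i$. By compatibility,
$$K\cap H^*_{u_i}(t)\cap H^*_{u_j}(t')\subset F\cup F'\qquad(i\neq j,\ t\in\Lambda_i,\ t'\in\Lambda_j).\tag{7}$$

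Surround each $q\in F'$ outside the primary holes by a *secondary hole* $T_q\subset\{\chi=1\}$, a round disk of diameter less than $\tau$. Keep all holes disjoint. If $T_q$ meets $M_i$, we require that $u_i$ map a neighbourhood of $T_q$ into a closed interval containing only $N_i(q)$ points of $\Lambda_i$.

*Step 3: removing small curves.* Call a component of the one-manifold $\{u_i^k\in\Lambda_i\}$ *small* if it is a closed curve of diameter less than $\eta$ that meets $M_i\cap K^k$.

For large $k$, non-small components belonging to different indices $i,j$ do not meet in $M_i\cap M_j\cap K^k$ outside the open holes. Otherwise, take subarcs of diameter comparable to $\eta$ through the meeting points and let $k\to\infty$. Their limits are nondegenerate level continua, contradicting (7). Fix such a $k>1/\eta$.

Start with $(1-\chi)u_i^k+\chi s_i(u_i^k)$. Slightly enlarge the disks bounded by the finitely many outermost small curves. For small $\omega$, the function is constant near the boundary of each enlarged disk. Replace it by that constant inside, and call the result $W_i$. This operation does not increase the oscillation on any connected set. For small $\omega$ satisfying (6), we obtain the following.

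* By (5), $|W_i-u_i|\le2\tau$ on $M_i$ outside the open primary holes.
* On a hole $T_q$ meeting $M_i$, the oscillation of $W_i$ is at most $b_i(q)$. Here $b_i(q)=a_i(q)+3\tau/|F|$ for primary holes and $b_i(q)=\delta N_i(q)$ for secondary holes. On the other holes put $b_i(q)=0$.
* On $M_i\cap M_j$ outside the holes, $dW_i\wedge dW_j$ vanishes in $K^k$ and is bounded by $|dU_i\wedge dU_j|$ elsewhere.

*Step 4: the conformal structure.* Keep the given structure on $Q$. Elsewhere use the metric $\lambda g_{\rm round}+\sum_i1_{M_i}dW_i^2$, in which $|\nabla W_i|\le1$ on $M_i$. As $\lambda\to0$, its area form tends to $(\sum_{i<j}1_{M_i\cap M_j}|dW_i\wedge dW_j|^2)^{1/2}$. By (6), for small $\lambda$ the energy of $W_i$ on $M_i$ outside $Q$ and the holes is at most $C\tau$.

The measurable Riemann mapping theorem and Koebe's theorem for finitely connected domains give a chart $f$ with holes $T_q$, conformal in this structure off the holes. Fuglede's lemma gives an upper gradient $g_i$ of $W_i\circ f^{-1}$ on $f(\operatorname{int}M_i)\setminus\bigcup D_q$, arbitrarily close in $L^2$ to the norm of its gradient. Extend $g_i$ by zero. Since $W_i=u_i$ near $Q$, (4) holds with error $C\tau$.

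For (3), consider any subcurve. If an endpoint lies in a primary disk, move it to the last exit from, or first entry to, that disk. This changes $u_i$ by at most $b_i(q)$. Estimate $W_i$ along the remaining curve, jumping from first entry to last exit at each disk met. No $b_i(q)$ is used twice, so (3) holds with error $C\tau$. ∎

**Lemma 3.** *Let $R=\{r<|z-c|<(1+\eta)r\}$, with $0<\eta\le1$. The mean cost of the concentric circles in $R$ is at most*
$$5\eta^{-1/2}\Big(\int_Rg^2+\sum_{D_q\cap R\ne\emptyset}b(q)^2\Big)^{1/2}.$$

*Proof.* If $D_q$ meets the circles whose radii fill an interval of length $l$, then $D_q\cap\overline R$ contains a disk of diameter $l$. Integrate over the radius and apply Cauchy–Schwarz. ∎

## 4. Thin continua

Fix a light test $u_0$. Let $\mathcal I$ be a $\sigma$-ideal of subsets of $K$ containing all points, such that $|u_0(Z\cap K_{u_0})|=0$ for $Z\in\mathcal I$. A set $C$ is *thin* if $C\cap K\in\mathcal I$.

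Choose a weight $\rho_0$, zero on $K$ and positive and continuous on $\Omega$, such that $|\nabla u_0|/\rho_0\to0$ at $K$.

**Lemma 4.** *A nondegenerate Hausdorff limit of thin continua of bounded $\rho_0$-length meets $\Omega$. A nondegenerate thin continuum of finite $\rho_0$-length is locally connected and has positive $\rho_0$-length.*

*Proof.* Let $C$ be a thin continuum, and let $t$ lie strictly between two values of $u_0$ on $C$. Some component of $H_{u_0}(t)$ separates two points of $C$, so $C$ meets $H^*_{u_0}(t)$. Thus $t\in u_0(C\cap\Omega)\cup u_0(C\cap K_{u_0})$, and
$$\operatorname{osc}(u_0,C)\le\int_{C\cap\Omega}|\nabla u_0|\,d\mathcal H^1.$$
If a limit as in the statement lies in $K$, it follows that $u_0$ is constant on it, so it is a point.

A continuum that passes close to a fixed point of $\Omega$ and leaves a fixed neighbourhood of it has $\rho_0$-length bounded below. Hence thin continua whose $\rho_0$-lengths tend to zero have diameters tending to zero. This proves the remaining assertions. ∎

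Fix a weight $\rho\ge c\rho_0$ with $c>0$, and put $a=\rho1_K$. Define
$$d(x,y)=\inf\{\ell_\rho(C\setminus\{x,y\}):C\text{ a thin continuum containing }x,y\}.$$
Then $d(x,z)\le d(x,y)+a(y)+d(y,z)$. By Lemma 4, arcs suffice in the infimum when $x\neq y$.

**Lemma 5.** *The function $d$ is lower semicontinuous.*

*Proof.* Let $x_n\to x$ and $y_n\to y\neq x$. Let thin arcs $\gamma_n$ join $x_n$ to $y_n$, with lengths, excluding endpoints, tending to $L<\infty$. Put $r_j=2^{-j-1}\operatorname{dist}(x,y)$ for $j\ge1$.

Let $\sigma_{n,-j}$ be the subarc between the first exits from $B(x,r_{j+1})$ and $B(x,r_j)$. Define $\sigma_{n,j}$ in the same way from the other end, using balls about $y$. Pass to a subsequence along which all these subarcs converge. By Lemma 4, their limits contain distinct points $z_j\in\Omega$. Cut $\gamma_n$ at points of $\sigma_{n,j}$ tending to $z_j$.

Since $\rho\in L^2$, there are arbitrarily small coordinate circles $S_j$ about $z_j$ with $\ell_\rho(S_j)<\varepsilon2^{-|j|}$. Take their diameters tending to zero, with consecutive circles bounding disjoint disks.

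For each pair of consecutive indices, choose the corresponding piece of some $\gamma_n$. Take $n$ so that the piece meets both circles and its length is within $\varepsilon2^{-|j|}$ of the lower limit of these lengths. The pieces and circles tend to $x$ and $y$ as $j\to\mp\infty$. Together with $x,y$, they form a thin continuum. Fatou's lemma gives $d(x,y)\le L+C\varepsilon$. ∎

**Lemma 6.** *Let $A,B$ be disjoint compact sets, with $a=0$ on $A\cup B$ and $d>\lambda>0$ on $A\times B$. For each $\varepsilon>0$ there is a test $u$ on $X$ with*
$$|u|\le\varepsilon\text{ on }A,\quad|u-\lambda|\le\varepsilon\text{ on }B,\quad\rho_u\le\rho\text{ on }K,\quad\|(\rho_u-\rho)_+\|\le\varepsilon.$$
*Moreover, $|u(C\cap K)|=0$ for every thin continuum $C$ with $\ell_\rho(C)<\infty$.*

*Proof.* Enumerate the pairs $(Y_k,\tau_k)$, where $Y_k$ is a closed ball from a countable base and $\tau_k>\max_{Y_k}a$ is rational. We will choose numbers $r_k>0$.

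A *jump of type $k$* joins points of $Y_k$ at distance at most $r_k$, and costs $\tau_k$. An *ordinary step* from $x$ to $y$ costs $d(x,y)$. A *chain* is a finite sequence of such moves with no two consecutive ordinary steps.

We choose $r_k$ so that the infimal cost of chains from $A$ to $B$ using types at most $k$ exceeds $\lambda$. For $k=0$ this holds by Lemma 5.

Suppose no $r_k$ works. Take chains of cost at most $\lambda+o(1)$ as $r_k\to0$. They have boundedly many moves, so we may assume that they have the same pattern and converge. By Lemma 5, the limit has cost at most $\lambda$. Its jumps of type $k$ go from a point $z\in Y_k$ to itself. Delete them, and merge ordinary steps that become consecutive. Each merger costs at most $a(z)<\tau_k$. This contradicts the choice at stage $k-1$.

Let $u(x)$ be the smaller of $\lambda$ and the infimal cost of a chain from $A$ to $x$. Then $u=0$ on $A$ and $u=\lambda$ on $B$. Since $a$ is upper semicontinuous, appending jumps shows that $|I_u(z)|\le a(z)$ for all $z$. Appending an ordinary step gives
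$$u(y)\le u(x)+a(x)+d(x,y)\le u(x)+\ell_\rho(C)$$
for every thin continuum $C\ni x,y$. Thus $u$ is continuous and $W^{1,2}_{loc}$ in $\Omega$, with $|\nabla u|\le\rho$. Lemmas 1 and 4, with $\mu=\ell_\rho$, give $|u(C\cap K)|=0$. Finally, smooth $u$. ∎

## 5. The alternative

**Proposition 7.** *Let $\mathcal F\ni u_0$ be countable and compatible. Let $p\in K$, let $J\not\ni p$ be a continuum or a point, and let $V$ be the component of $X\setminus J$ containing $p$. For $0<\alpha<1/100$ there is a test, compatible with every member of $\mathcal F$, of one of the following kinds.*

*(I) A test $u$ on $X$ with $\|\rho_u\|\le3/\alpha$. It is continuous at all points of $J\cup\{p\}$, less than $1/3$ near $p$, and greater than $2/3$ near $J$.*

*(II) A test $v$ on $V$ with $\mu_v(V\setminus\{p\})\le9\alpha^2$. It oscillates by at least $1/3$ on every Jordan curve in $V$ that surrounds $p$ in $V$.*

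*Proof.* Use the ideal
$$\mathcal I=\{Z\subset K:|w(Z\cap K_w)|=0\text{ for all }w\in\mathcal F\}.$$
For $w\in\mathcal F$ and a.e. $t$, the set $H^*_w(t)$ is thin, by compatibility and Fubini's theorem. By (1) and Lemma 4, each compact part of $H_w(t)$ has countably many nondegenerate components. Therefore
$$H^*_w(t)\text{ is a countable union of thin, locally connected continua for a.e. }t.\tag{8}$$

Put $A=V\setminus\{p\}$. Let $\Gamma$ be the set of injective paths $\gamma:[0,1]\to X$ from $p$ to $J$ such that

* $\gamma^\circ=\gamma((0,1))$ lies in $A$;
* for each $w\in\mathcal F$ and a.e. $t$, the set $\gamma\cap K\cap H^*_w(t)$ is a finite set of discontinuities of $w$.

The $\sigma$-compactness noted in §2 shows that $\Gamma$ is Borel. Hence it has a complete separable metric whose topology refines the uniform topology [K, §13]. By the Borel–Cantelli lemma, the second condition holds for every thin arc with $\ell_{\rho_w}(\gamma)<\infty$ for all $w\in\mathcal F$.

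Call $S\subset\Gamma$ *negligible* if there are a weight $\rho$ and a finite atomless measure $\nu$ on $K$ such that every $\gamma\in S$ has $\ell_\rho(\gamma^\circ)=\infty$ or $\nu(\gamma)>0$. The negligible sets form a $\sigma$-ideal. Let $L_\rho(S)$ be the essential infimum of $\ell_\rho(\gamma^\circ)$ on $S$ with respect to this ideal.

**Case 1: $L_\rho(\Gamma)>\alpha$ for some $\rho$ with $\|\rho\|\le1$.**

Let $(\rho_1,\nu)$ witness the negligibility of $\{\ell_\rho(\gamma^\circ)\le\alpha\}$. Add to $\rho/\alpha$ small positive multiples of $\rho_0$, $\rho_1$ and all the $\rho_w$. Set the result to zero on $K\cap(J\cup\{p\})$. This gives a weight $\rho'$ with $\|\rho'\|\le2/\alpha$.

Use the ideal of $\nu$-null members of $\mathcal I$. For this ideal and $\rho'$, we have $d\ge1$ on $\{p\}\times J$. Lemma 6 with $\lambda=3/4$ gives a test $u$ as in (I).

For a.e. $t$, the continua in (8) are $\nu$-null and have finite $\rho'$-length. Hence $|u(H_w^*(t)\cap K)|=0$, and Fubini's theorem gives compatibility.

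**Case 2: $L_\rho(\Gamma)\le\alpha$ whenever $\|\rho\|\le1$.**

We first construct a random arc, with values in a compact subset of $\Gamma$, such that
$$\mathbb E\,\ell_\rho(\gamma^\circ)\le2\alpha\|\rho\|\ \text{ for weights vanishing on }K,\qquad\sum_{q\in K\cap A}\mathbb P(q\in\gamma)^2\le4\alpha^2.\tag{9}$$

For non-negligible $S$, the function $\rho\mapsto L_\rho(S)$ is finite and concave on the positive cone of $L^2(\Omega)\oplus\ell^2(K)$. If $\sum\|\rho_n-\rho\|<\infty$, then $\ell_{|\rho_n-\rho|}(\gamma^\circ)\to0$ off a negligible set. So this function is upper semicontinuous in norm, and hence weakly.

A *scheme* is a finite list of closed non-negligible *pieces* $S_i\subset\Gamma$ with positive masses $m_i$ of sum one. Put
$$\Lambda(\rho)=\sum m_iL_\rho(S_i),\qquad\|\Lambda\|=\max_{\|\rho\|\le1}\Lambda(\rho),\qquad\beta=\sum m_i1_{|S_i|},$$
where $|S_i|$ is the closure of the union of the arcs in $S_i$. We call $\|\Lambda\|$ the norm of the scheme.

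A *refinement* distributes the mass of each piece among finitely many closed non-negligible subsets of it. Refining increases $\Lambda$ and decreases $\beta$. Mixtures of refinements are refinements, and $\Lambda,\beta$ are affine under mixing. We use three operations.

*(i) Splitting.* Suppose countably many closed sets $E_j$ cover $\Gamma$ up to a negligible set. Then $L_\rho(S)=\inf_jL_\rho(S\cap E_j)$. By minimax, there is a refinement with each piece inside some $E_j$ and with arbitrarily small increase of norm.

In particular, we can make the pieces small in diameter. We can also make a given $q\in K\cap A$ *decided*: for each piece, either all its arcs contain $q$, or $q\notin|S_i|$. For this, use the closed sets $\{\gamma\ni q\}$ and $\{\operatorname{dist}(q,\gamma)\ge1/n\}$.

*(ii) Bounding atoms.* Given a scheme and $\delta>0$, there are a finite $F\subset K\cap A$ and $\eta>0$ with the following property. In every refinement of norm less than $\|\Lambda\|+\eta$, every decided $q\notin F$ has $\beta(q)\le\delta$.

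Indeed, let $\rho_*$ attain $\|\Lambda\|$. Put $F=\{q\in K\cap A:\rho_*(q)>t\}$ and $\eta=t^2$. Testing the refinement on $\rho_*+t1_{\{q\}}$ gives
$$\|\Lambda\|+t\beta(q)\le(\|\Lambda\|+t^2)(1+3t^2)^{1/2}.$$
Take $t$ small.

*(iii) Spreading.* Take a refinement as in (ii) and a compact set $Y\subset(K\cap A)\setminus F$. There is a further refinement, with arbitrarily small increase of norm, such that $\beta\le4\delta$ on $Y$.

To see this, let $\nu$ be a probability measure on $Y$, with atomless part $\nu_c$. Decide finitely many atoms carrying all but $\delta$ of the atomic mass. Then split by the closed sets $\{\gamma\subset N\}$, where $N$ ranges over finite unions of closed basic balls with $\nu_c(N)<\delta$. These sets cover all arcs with $\nu_c(\gamma)=0$. The result has $\int\beta\,d\nu\le3\delta$. Since $\beta$ is upper semicontinuous, we may apply minimax to the measures $\nu$ and the refinements obeying the desired norm bound. This proves the claim.

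Start with the single piece $\Gamma$, and refine successively. At stage $n$:

1. Make the pieces have diameter less than $1/n$.
2. Apply (ii) with $\delta=1/n$, obtaining a finite set $F_n$ and a norm bound.
3. Decide the points of $F_n$.
4. For each $j\le n$, make $\beta\le4/j$ on the $n$th set of a compact exhaustion of $(K\cap A)\setminus F_j$.

Always keep the norm strictly below $2\alpha$ and below all bounds obtained so far.

The pieces form a finitely branching tree, and the masses define a probability measure on its branches. Each branch determines an arc of $\Gamma$, continuously. This is our random arc.

At each stage $\mathbb P(q\in\gamma)\le\beta(q)$, so this probability vanishes on $(K\cap A)\setminus\bigcup F_n$. Testing $\Lambda$ on weights supported on finitely many decided points gives the second bound in (9).

For $0\le\rho\in C_c(\Omega\cap A)$, the function $\ell_\rho$ is lower semicontinuous on $\Gamma$. Hence the sums $\sum m_i\inf_{S_i}\ell_\rho$, which are at most $2\alpha\|\rho\|$, increase to $\mathbb E\ell_\rho$. So the mean length measure of $\gamma^\circ$ in $\Omega$ has a density $\omega$ with $\|\omega\|_2\le2\alpha$. This proves (9). Since points have zero capacity, it also gives $\mathbb P(x\in\gamma)=0$ for $x\in\Omega\cap A$.

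*The function $v$.* Identify $(V,p)$ topologically with $(\mathbb C,0)$, and cover $A$ by $\zeta\mapsto e^{2\pi i\zeta}$. Lift $\gamma^\circ$ to a proper line $\tilde\gamma$ with $\operatorname{Re}\tilde\gamma(1/2)\in[0,1)$. It divides the plane into a left and a right side. By compactness of the family of arcs, these lifts are uniformly bounded in each horizontal strip. Therefore
$$n_\gamma(\zeta)=\sum_{k\in\mathbb Z}\big(1[\zeta-k\text{ lies to the right of }\tilde\gamma]-1[k<0]\big)$$
is locally bounded, uniformly in $\gamma$. It satisfies $n_\gamma(\zeta+1)=n_\gamma(\zeta)+1$. Put $\theta=\mathbb E n_\gamma$.

The translates of $\tilde\gamma$ are disjoint. Hence, along a lift of any arc $\sigma\subset A$,
$$\operatorname{osc}\theta\le\mathbb E\,\#(\gamma\cap\sigma).\tag{10}$$
By bounded convergence, the band of $\theta$ at a point over $x$ has length at most $\mathbb P(x\in\gamma)$. Thus $\theta$ is continuous over $\Omega$. Integrating (10) over parallel segments in conformal coordinates shows that it is $W^{1,2}_{loc}$ there, with $|\nabla\theta|\le\omega$.

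Let $v=\operatorname{dist}(\theta,\mathbb Z)$ on $A$, and $v(p)=0$. By (9), its energy off $p$ is at most $8\alpha^2$. Along a lifted loop surrounding $p$, the bands of $\theta$ cover an interval of length one, and each has length at most $2\alpha$. So $v$ oscillates by at least $1/2-4\alpha$ on the loop.

For compatibility, fix $w\in\mathcal F$. On $H^*_w(t)\cap A$ define the measure $\mu_t(S)=\mathbb E\,\#(\gamma\cap S)$. By the definition of $\Gamma$ and (9),
$$\int\mu_t(H_w^*(t)\cap A)\,dt\le\mathbb E\,\ell_{\rho_w}(\gamma^\circ)<\infty,$$
and $\mu_t$ vanishes on $K_w$ for a.e. $t$. Now (8), (10) and Lemma 1 show that $v(K_w\cap V\cap\{w=t\})$ is null for a.e. $t$. Hence $(w,v)(K_w\cap V)$ has area zero. Smoothing $v$ preserves this and gives (II). ∎

## 6. Proof of Theorem D

**Step 1: selection.** Let $\mathcal M(\mathcal F)$ be the set of Hausdorff limits, in $\hat{\mathbb C}\times X$, of the graphs of $f_n^{-1}$ along $\mathcal F$-sequences. It is nonempty by Proposition 2 and closed by a diagonal argument. It decreases as $\mathcal F$ grows.

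Enumerate a base $O_k$ of the space of compact subsets of $\hat{\mathbb C}\times X$. Start with $\mathcal F_0$. At step $k$, pass to a countable compatible extension whose set $\mathcal M$ misses $O_k$, if there is one. Let $\mathcal F$ be the union, and fix $G\in\mathcal M(\mathcal F)$. Then
$$G\in\mathcal M(\mathcal F')\quad\text{for every countable compatible }\mathcal F'\supset\mathcal F.\tag{11}$$
Otherwise $\mathcal M(\mathcal F')$ would miss some $O_k\ni G$, which would have been excluded at step $k$.

**Step 2: $G$ is the graph of a model.** Take an $\mathcal F$-sequence converging to $G$. By normality, we may assume that it converges locally uniformly on $\Omega$. On each component the limit is injective or constant, and near $\Delta$ it is injective.

Fix $z$ and put $Z=\{x:(z,x)\in G\}$. For $z=\infty$ this is a point, so let $z\in\mathbb C$. If $r_n\to0$ slowly enough, then $f_n^{-1}(\overline B(z,s_n))\to Z$ for all choices $s_n\in[r_n,\sqrt{r_n}]$. So $Z$ is connected, and every point of $\partial Z$ is a limit of points of $f_n^{-1}(\partial B(z,s_n))$.

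For the continuous test $u_0$, (4) gives $\sum b_n(q)^2\to0$. The number of dyadic annuli between $r_n$ and $\sqrt{r_n}$ tends to infinity. By Lemma 3 we can choose $s_n$ so that the cost of $\partial B(z,s_n)$ tends to zero. Hence $u_0$ is constant on $\partial Z$.

Suppose $Z$ is nondegenerate. It has no isolated points, so it contains each component of $\Omega$ that it meets. Also $Z\neq X$. Thus $\partial Z\subset K$, and $\partial Z$ is totally disconnected by lightness. It cannot separate the sphere, so $Z=\partial Z$. This is a contradiction.

Therefore $G$ is the graph of a continuous map $\varphi$, and $f_n^{-1}\to\varphi$ uniformly. The fibres of $\varphi$ are connected, by the argument used for $Z$. Its inverse on $\Omega$ is $\lim f_n$. So $\varphi$ is a model.

**Step 3: excluding alternative (I).** Fix $c\in\mathbb C$, $\delta>0$ and $\alpha$. We claim that there is $r\in(0,\delta)$ such that no test of kind (I) is compatible with $\mathcal F$ when
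$$\varphi^{-1}(p)\text{ and }\varphi^{-1}(J)\text{ both have diameter at least }\delta\text{ and meet }B(c,r).\tag{12}$$

Put $x=\varphi(c)$ and $r_1=\delta/8$. Only finitely many fibres contain a disk of any given diameter. So we can choose $r_{j+1}<r_j/4$ such that $\overline B(c,2r_{j+1})$ meets no fibre, other than $\varphi^{-1}(x)$, containing a disk of diameter $r_j/2$. Fix $N>3600/\alpha^2$, and put $r=r_N$ and $R_j=\{r_j<|z-c|<2r_j\}$ for $j\le N$.

Suppose $u$ is a compatible test of kind (I). By (11), there is an $(\mathcal F\cup\{u\})$-sequence converging to $G$.

Each concentric circle in $R_j$ meets both continua in (12). For large $n$, every arc joining them has cost greater than $1/4$, by (3). We may omit $b_n(x)$ from this estimate for at least one arc of each circle. Indeed, if $x\in J\cup\{p\}$, then $b_n(x)\to0$. Otherwise $D_x^n$ eventually misses both continua, and one of the two joining arcs avoids it. Lemma 3 now gives
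$$\int_{R_j}g_n^2+\sum_{q\ne x,\ D^n_q\cap R_j\ne\emptyset}b_n(q)^2\ge\frac1{400}.$$

Any limit of disks $D_q^n$ lies in one fibre. If the disks meet two of the annuli, that fibre is $\varphi^{-1}(x)$, by the choice of the radii. So their marks tend to $x$. By (4), their total squared weight, excluding $b_n(x)$, tends to zero. Summing over $j$ gives $N/400\le9/\alpha^2$, a contradiction.

**Step 4: using alternative (II).** Given $0<\eta\le1$, take $\alpha<\sqrt\eta/100$ and assume (12). By Proposition 7, any countable compatible extension of $\mathcal F$ can be extended by a test $v$ of kind (II). It is discontinuous at $p$, so $p$ is eventually a mark.

Write $(1+\eta)D$ for the concentric enlargement of $D$. Along every sequence for the extended family, and for each compact $M\subset V$,
$$(1+\eta)D_p^n\not\subset f_n(M)\quad\text{for large }n.\tag{13}$$
Otherwise every concentric circle in $(1+\eta)D^n_p\setminus D_p^n$ has cost at least $1/4$. But (4) and Lemma 3 bound their mean cost by $20\alpha/\sqrt\eta<1/4$.

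If $J=\{q\}$ with $q\in K$, extend $v$ to $X$ by $v(q)=0$. Then $q$ is also eventually a mark, and the same estimate gives
$$(1+\eta)D^n_p\cap D_q^n\ne\emptyset\quad\text{for large }n.\tag{14}$$

**Step 5: only finitely many fibres have diameter at least $\delta$.** Otherwise such fibres accumulate at some $c$. Take $r$ as above for $\eta=1$, and choose $17$ of these fibres meeting $B(c,r)$. Adding finitely many tests, we obtain (14) for all ordered pairs of them.

Let $D$ be the smallest of the corresponding $17$ disks in one chart. Each of the disks contains a translate of $D$ lying in $4D$. This is impossible by area.

**Step 6: the fibres are round.** Let $\Phi=\varphi^{-1}(p)$ be nondegenerate. Take $c\in\partial\Phi$ and $0<\eta<\min(1,\operatorname{diam}\Phi/2)$. By Step 5, there is $\delta<\eta/4$ such that all other fibres meeting $\overline B(c,2\delta)$ have diameter less than $\eta/2$. Take the corresponding $r$.

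The complement of $\Phi$ is connected. So some arc in $\overline B(c,2\delta)\setminus\Phi$ joins $B(c,r)$ to $\partial B(c,2\delta)$. Let $J$ be its image under $\varphi$. Then (12) holds, and $\varphi^{-1}(J)\subset B(c,\eta)$.

The continuum $\varphi(\hat{\mathbb C}\setminus B(c,\eta))$ contains $p$ and misses $J$. Let $M$ be a compact neighbourhood of it in $V$. Along sequences converging to $G$, (13) gives $\operatorname{dist}(c,D_p^n)\le3\eta$ for large $n$.

Add such tests successively for a countable dense set of points $c\in\partial\Phi$ and a sequence $\eta\to0$. By (11), some sequence for the resulting family converges to $G$. Along a subsequence, $D_p^n$ tends to a closed disk $D$ with $\partial\Phi\subset D\subset\Phi$. The complement of $D$ is connected, misses $\partial\Phi$, and contains $\infty\notin\Phi$. Hence $\Phi=D$.

**Step 7: inequality (2).** Let $g=|\nabla(u\circ\varphi)|$ on $\varphi^{-1}(\Omega)$ and $g=0$ elsewhere. Choose a compact $Q\subset\Omega$ and a finite $F\subset K$ with $\mu_u(X\setminus(Q\cup F))<\tau^2$. Fix a large disk $B$. By (4) and convergence near $Q$,
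$$\limsup\|(g_n-g)_+\|_{L^2(B)}\le\tau,\qquad\limsup\sum_{q\notin F}b_n(q)^2\le\tau^2.$$

The pairs $(z,w)\in B^2$ whose segment meets a disk of radius $s$ have measure at most $C_Bs$. The disks are disjoint. By Cauchy–Schwarz, these two errors therefore contribute at most $C_B\tau+o(1)$ to the integral over $B^2$ of the cost of $[z,w]$.

For $q\in F$ we have $\limsup b_n(q)\le\rho_u(q)$. Also, a segment meeting infinitely many $D^n_q$ meets $\varphi^{-1}(q)$. Apply (3) and Fatou's lemma, and let $\tau\to0$. ∎

**Remark.** The hypothesis of a light test cannot be dropped, even if a model exists. Remove an arc $L$ from $X$ and identify the rest with $\mathbb C$. Tile $\mathbb C$ locally finitely by squares whose diameters in $X$ tend to zero, and let $\Omega$ be the union of the open squares.

To get a model, identify $X$ with $\hat{\mathbb C}$ and map a small Euclidean square inside each tile conformally onto that tile. Collapse the surrounding annulus along arcs, fixing the tile boundary and $L$, and normalize.

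The inverse of a circle model would be continuous off a countable set. By Morera's theorem it would extend to a univalent map of $\mathbb C$. Its image would omit only one point, leaving no room for the preimage of $L$.

## 7. Welding

Here $X=X_h$, $\Omega=\mathbb D\cup\mathbb D^*$ and $K=\mathbb T$, with $\Delta\subset\mathbb D^*$.

**Lemma 8.** *For every $h$ there is a light test.*

*Proof.* Consider the Banach space of $u\in C(\mathbb T)$ with $u,u\circ h^{-1}\in H^{1/2}(\mathbb T)$. Harmonic extension to both sides makes its elements continuous tests. By Baire's theorem, it suffices to find, for each proper closed arc $I$, an element that is not constant on $I$.

Suppose some probability measure $\mu$ on $I$ has finite logarithmic energy, and so does $h_*\mu$. Split $I$ into two arcs of equal mass. Let $u$ be a primitive of the difference of the two restrictions of $\mu$. It is continuous and nonconstant on $I$. A measure $\sigma$ of finite energy satisfies $\sum_{n\neq0}|\hat\sigma(n)|^2/|n|<\infty$, so $u$ belongs to the space.

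Suppose there is no such measure. Then for each probability measure $\mu$ on $I$, integration against $\mu$ or against $h_*\mu$ is unbounded in the $H^{1/2}$ norm. By minimax, there are continuous $u_n,w_n\ge0$ of $H^{1/2}$ norm at most $2^{-n}$ with $u_n+w_n\circ h\ge1$ on $I$.

The sets $\{\sum u_n=\infty\}$ and $\{\sum w_n=\infty\}$ are null for all measures of finite energy, so they have zero capacity. Thus $h|_I$ is log-singular. Extend it to a log-singular circle homeomorphism, using a piece of any log-singular map, adjusted by Möbius maps, on the complementary arc.

By [B, Theorem 3], the extension is a welding $g^{-1}\circ f$. Take $u=\psi\circ f$, where $\psi$ is a smooth bump at a point of $f(\operatorname{int}I)$ that vanishes on $f(\mathbb T\setminus I)$. Then $u\circ h^{-1}=\psi\circ g$, and both functions lie in $H^{1/2}$. ∎

**Proof of Theorem B.** Lemma 8 and Theorem D give a circle model $\varphi$. Take $f=\varphi^{-1}|_{\mathbb D}$, $g=\varphi^{-1}|_{\mathbb D^*}$ and $D_x=\varphi^{-1}(x)$. ∎

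### Proof of Theorem A

**(a)⇒(c).** Identify $X_h$ with $\hat{\mathbb C}$ by the welding, with $x=0$. Use the density $1/(|z|\log(1/|z|))$ on $|z|<1/2$. Each arc in question attains, within $\Omega$, all but countably many small values of $|z|$. So its length is infinite.

**(c)⇒(b).** Let $\rho$ be the density in (c). Use Lemma 8, the ideal of countable sets, and the weight $\varepsilon(\rho+\rho_0)$, which vanishes on $K$. Then $d(x,y)=\infty$ for $y\ne x$. Apply Lemma 6 with $A=\mathbb T\setminus I$, $B=\{x\}$ and $\lambda=1$. Truncating and rescaling the resulting continuous test gives a competitor of energy $O(\varepsilon^2)$.

**(b)⇒(a).** Multiply the harmonic extensions in (b) by fixed cutoffs on each side, apply Poincaré's inequality, and truncate. We obtain *barriers*: for $x\in\mathbb T$ and any neighbourhood $U$ of $x$ in $X$, there are continuous functions $X\to[0,1]$, equal to $1$ near $x$, supported in $U$, with arbitrarily small energy on $\Omega$.

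Say that a model $\varphi$ *retains* a continuous function $F$ on $X\setminus\{\infty\}$ if $F\circ\varphi\in W^{1,2}_{loc}(\mathbb C)$ and its gradient vanishes a.e. on $\varphi^{-1}(K)$. For a continuous test, (2) implies retention, by absolute continuity on lines. Let $s(\varphi)$ be the supremum of the diameters of the fibres.

**Lemma 9.** *Assume (b). Given a circle model $\varphi$ and $\varepsilon>0$, there are a model $\psi$ and a continuous $F:X\setminus\{\infty\}\to\mathbb C$ such that:*

1. *$\psi$ retains every function that $\varphi$ retains;*
2. *$F=\psi^{-1}$ on $\{|z|>10\}\subset\Delta$, and $\|\bar\partial F\|_{L^2(\Omega)}\le\varepsilon$;*
3. *$|F(\psi(z))-z|\le2s(\psi)+\varepsilon$ for all $z\in\mathbb C$;*
4. *some circle model retains $F$.*

*Proof.* Put $E=\varphi^{-1}(K)$. Let $\Phi_k=\xi_k+iv_k=z+O(1/z)$ be the quasiconformal solution of
$$\bar\partial\Phi_k=\tfrac{k-1}{k+1}1_E\,\overline{\partial\Phi_k}$$
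[AIM, Chapter 6]. Then $\operatorname{div}((1+(k-1)1_E)\nabla v_k)=0$. So $v_k$ minimizes
$$\mathcal J_k(v)=\int_{\mathbb C}|\nabla(v-\operatorname{Im}z)|^2+(k-1)\int_E|\nabla v|^2.$$
A competitor vanishing near $E$ shows that the minima are bounded. For $l>k$,
$$\mathcal J_l(v_l)\ge\mathcal J_k(v_k)+\|\nabla(v_l-v_k)\|_2^2.$$
Hence the gradients are Cauchy in $L^2$.

The $v_k$ are coordinates of normalized homeomorphisms, with locally bounded energy, so they are equicontinuous by the Courant–Lebesgue lemma. They therefore converge locally uniformly to a continuous $v$. Its gradient vanishes a.e. on $E$, so $v$ is constant on each fibre of $\varphi$.

Fix a large $k$ and put $\psi=\varphi\circ\Phi_k^{-1}$. Quasiconformal invariance of $W^{1,2}_{loc}$ gives property 1.

*The imaginary part.* Let $(q_j)$ be a dense sequence of distinct points of $\mathbb T$ that includes all points with nondegenerate fibre. Let $N\subset\mathbb R$ be an open set of small measure containing every $v(\varphi^{-1}(q_j))$. Put $\lambda(t)=\int_0^t1_{\mathbb R\setminus N}$ and
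$$Y=v_k+\chi\cdot(\lambda\circ v-v_k).$$
Here $\chi$ is a fixed cutoff, equal to $1$ on $B(0,3)$ and supported in $B(0,4)$.

For large $k$ and small $N$, the function $Y$ is as close to $v_k$ as we wish, uniformly and in gradient norm. It descends to a continuous function on $X\setminus\{\infty\}$, which $\varphi$ retains. This function is locally constant on an open set $O\subset X\setminus\Delta$ containing all the $q_j$.

*The real part.* Regard $\xi_k$ as a function $\xi$ on $X\setminus\{\infty\}$ by evaluating it at the centre of each fibre. It is continuous off $\{q_j\}$. Its oscillations $o_j$ at $q_j$ satisfy $o_j\le s(\psi)$ and $o_j\to0$.

Choose barriers $\beta_j$ at $q_j$, supported in neighbourhoods $U_j\subset O$, and put
$$\theta_j=\beta_j\prod_{i<j}(1-\beta_i),\qquad\Xi=\xi+\sum_j(\xi(q_j)-\xi)\theta_j.$$
Fix a small $\varepsilon'$. Choosing first $U_j$ and then $\beta_j$, we arrange that $|\xi(q_j)-\xi|\le o_j+2^{-j}\varepsilon'$ on $U_j$, and that the $j$th summand has gradient norm at most $2^{-j}\varepsilon'$ on $\Omega$.

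Since $\sum\theta_j\le1$, the series converges uniformly, and $|\Xi-\xi|\le s(\psi)+\varepsilon'$. The $m$th approximation to $\Xi$ is
$$\sum_{j\le m}\xi(q_j)\theta_j+\xi\prod_{j\le m}(1-\beta_j),$$
which is continuous off $\{q_j:j>m\}$. So $\Xi$ is continuous.

On each arc of $\mathbb T$, some barrier supported in $O$ is nonconstant. By Baire's theorem, we can add to $\Xi$ a continuous function vanishing off $O$, small uniformly and in energy, so that $\Xi$ is nonconstant on every arc of $\mathbb T$.

Smooth $\Xi$ and $Y$ in $\Omega$, leaving them unchanged on $\{|z|>10\}$. Then $F=\Xi+iY$ has properties 2 and 3. The model $\varphi$ still retains $Y$, because the change is continuous, has finite energy and vanishes on $K$.

*Compatibility.* Cut off $\Xi$ and $Y$ near $\infty$ to make them tests. Let $g$ be a locally square-integrable upper gradient of $\xi_k$. By the Sobolev coarea formula [MSZ], for a.e. $t$ the set $\{Y\circ\varphi=t\}$ has finite length and finite $g$-length, and meets $E$ in length zero.

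Its nondegenerate components are countably many and locally connected, and they cover $\varphi^{-1}(H_Y^*(t))$. By Lemma 1, $\xi_k(E\cap\varphi^{-1}(H_Y^*(t)))$ is null.

Now $\Xi=\xi$ on $K\setminus O$, while $Y$ takes countably many values on $K\cap O$. Hence $(Y,\Xi)(K_Y)$ has area zero. Theorem D, with light test $\Xi$, gives property 4. ∎

**Lemma 10.** *For each $\eta\in(0,1)$ there is $\varepsilon\in(0,\eta)$ with the following property. If $F,\psi$ satisfy properties 2 and 3, and a model $\psi'$ retains $F$, then $s(\psi')\le6\eta$, and*
$$|z-z'|\le2s(\psi)+4\eta\quad\text{whenever }\psi(z)=\psi'(z').$$

*Proof.* The function $G=F\circ\psi'-\mathrm{id}$ is holomorphic and $O(1/z)$ outside a disk $B(0,R)$, with $R\geq1$ absolute. It satisfies $\|\partial G\|_2=\|\bar\partial G\|_2\le\varepsilon$. By Poincaré's inequality, its $W^{1,2}$ norm on $B(0,10R)$ is $O(\varepsilon)$, and $|G|=O(\varepsilon)$ outside $B(0,2R)$.

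For small $\varepsilon$, every $z'$ is therefore the centre of a circle $S$, of radius between $\eta$ and $2\eta$, on which $|G|\le\eta$.

Suppose the fibre of $\psi'$ over $x$ has diameter greater than $4\eta$. For each $z'$ in it, the fibre meets the corresponding circle $S$, so $|z'-F(x)|\le3\eta$. This proves the first assertion.

By property 3, $\psi^{-1}(\psi'(S))\subset\overline B(z',2s(\psi)+4\eta)$. If $z$ lay outside this disk, we could join it to $\infty$ by a ray $L$ avoiding the disk. Then $(\psi')^{-1}(\psi(L))$ would be a continuum joining $z'$ to $\infty$ and missing $S$, which is impossible. ∎

We now finish the proof. Put $\eta_n=2^{-n}$, and take $\varepsilon_n$ from Lemma 10. Start with a circle model $\varphi_1$. Given $\varphi_n$, Lemma 9 provides $\psi_n$, $F_n$, and a circle model $\varphi_{n+1}$ retaining $F_n$. Then $\psi_{n+1}$ also retains $F_n$.

By Lemma 10, $s(\psi_{n+1})\le6\eta_n$. Moreover, points of $\psi_n^{-1}(x)$ and $\psi_{n+1}^{-1}(x)$ are within $d_n=2s(\psi_n)+4\eta_n$ of each other. Since $\sum d_n<\infty$, the sets $\psi_n^{-1}(x)$ converge uniformly to points $H(x)$.

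The map $H:X\to\hat{\mathbb C}$ is continuous, because each $\psi_n^{-1}$ has closed graph. Its fibres are nonempty and connected, since they are decreasing intersections of continua:
$$H^{-1}(z)=\bigcap_n\psi_n\Big(\overline B\big(z,\textstyle\sum_{m\ge n}d_m\big)\Big).$$

By normalization, $H$ is conformal on $\mathbb D^*$. By Schwarz reflection it is not constant on any arc of $\mathbb T$. Hence it is nonconstant on $\mathbb D$, and therefore conformal there. A nondegenerate fibre would have to be an arc of $\mathbb T$ or all of $\mathbb T$, which is excluded. So $H$ is a homeomorphism, and its restrictions to the two disks weld $h$. ∎

## 8. Proof of Theorem C

After scaling, assume $\Delta=\{|z|\ge1\}\subset\Omega$. Collapse each complementary component to a point. By Moore's theorem the quotient $X$ is a sphere, and $K$ is totally disconnected. A function $u$ as in (b) becomes a test when we assign it a cluster value at each point of $K$.

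**(a)⇒(b).** Apply Theorem D to $\{0,u\}$. Then $\varphi^{-1}$ maps $\Omega$ conformally onto a circle domain whose complementary components are the fibres over $K$. By rigidity and normalization, this map is the identity. So $\varphi$ is the quotient map, and (2) is (b).

**(c)⇒(b).** The bands of $u$ over a continuum containing $x,y$ cover the interval between $u(x)$ and $u(y)$. If the continuum meets $K$ in a countable set, their union has measure at most its $\rho_u$-length.

**(b)⇒(c).** Use the ideal of countable sets and the weight $\rho+\varepsilon\rho_0$. Let $A,B\subset\Omega$ be disjoint closed rational disks.

Every weight gives finite length to a.e. segment. Hence, if we apply Lemma 6 with summable errors, the lengths of the errors tend to zero on a.e. segment. By (b),
$$\min_{A\times B}d\le\ell_{\rho+\varepsilon\rho_0}([x,y])\quad\text{for a.e. }(x,y)\in A\times B.$$
Shrink $A,B$ to $x,y$, apply Lemma 5, and let $\varepsilon\to0$ along a sequence.

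**(b)⇒(a).** Let $f=z+O(1/z)$ map $\Omega$ conformally onto a circle domain. A complementary component $q$ of radius $r_q\geq0$ corresponds to a component $q'$ with centre $c'_q$ and radius $r'_q\ge0$. Both $\sum r_q^2$ and $\sum r_q'^2$ are finite.

Apply (b) to $\operatorname{Re}f$ and $\operatorname{Im}f$, cut off near $\infty$. By Fubini's theorem and continuity, there are two perpendicular directions such that, on a.e. line in either direction,
$$|f(x)-f(y)|\le2\int_{[x,y]\cap\Omega}|f'|\,ds+4\sum_{q\cap[x,y]\ne\emptyset}r'_q$$
for all $x,y\in\Omega$ on the line.

Extend $f$ to a function $F$ by putting $F=c_q'$ on $q$. On each line, $\Omega$ is dense outside the chords of the disks. The cluster values of $f$ at $q$ lie in $q'$. So the last inequality bounds the variation of $F$ on a.e. line. Integrating over the lines shows that $F\in BV_{loc}$, with
$$|DF|\le C\Big(|f'|1_\Omega\,dA+\sum_qr'_q\,\mathcal H^1|_{\partial q}\Big).$$

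On each circle $\partial q$ we have $DF=(F^+-c'_q)\otimes n\,\mathcal H^1$, where $F^+$ is the outer trace and $n$ the outer normal [AFP, §3.7]. The trace lies in $q'$. So this circle contributes at most $2\pi r_qr_q'$ to $\operatorname{div}F$.

For large $R$, the flux of $f$ through $|z|=R$ is $2\pi R^2$. With $\Omega_R=\Omega\cap B(0,R)$, we obtain
$$\begin{aligned}2\pi R^2&\le2\int_{\Omega_R}\operatorname{Re}f'+2\pi\sum r_qr'_q\\&\le\Big(|\Omega_R|+\pi\sum r_q^2\Big)+\Big(\int_{\Omega_R}|f'|^2+\pi\sum r_q'^2\Big)-\int_{\Omega_R}|f'-1|^2.\end{aligned}$$
Each bracket is at most $\pi R^2$, the second by the area theorem. Hence $f'=1$, and $f$ is the identity. ∎
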